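\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,booktabs}
\usepackage[a4paper,margin=2.3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\kk}{\mathbf k}
\newcommand{\gn}{\mathfrak g}
\newcommand{\bd}{\boldsymbol\delta}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\leg}[2]{\bigl(\tfrac{#1}{#2}\bigr)}

\title[Sign changes in half-integral weight]{A positive proportion of sign changes for half-integral weight cusp forms of arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11F30; Secondary: 11F33, 11F37, 11F46}

\begin{document}
\begin{abstract}
Let $f$ be a cusp form of half-integral weight on $\Gamma_1(N)$, with real Fourier coefficients, which is not a linear combination of unary theta series. We prove unconditionally that its coefficients change sign $\asymp X$ times in $[X,MX]$, for every fixed $M>1$. This replaces the bound $X^{1-\eps}$ of Das and Sarkar by the true order of magnitude, in all weights and levels. In fact every finite pattern of signs occurs with positive frequency along progressions of bounded difference.

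The main step is a $2$-adic proof that a positive proportion of the square-free coefficients are non-zero. We apply it also to fundamental Fourier coefficients of Siegel cusp forms of even degree.
\end{abstract}
\maketitle

\section{Introduction}
Real Fourier coefficients of a cusp form are expected to change sign at a positive proportion of the places where they do not vanish. In integral weight this is known: Matom\"aki and Radziwi\l\l{} \cite{MR} proved it for eigenforms of level one, and Das and Sarkar \cite{DS} for all cusp forms on $\Gamma_1(N)$.

In half-integral weight the squares of the coefficients of an eigenform are central values of quadratic twists \cite{Wa}, so a positive proportion of sign changes includes a positive proportion of non-vanishing twists. Lester and Radziwi\l\l{} \cite{LR} obtained such a result under GRH, for eigenforms in the plus space of level $4$. The unconditional arguments of \cite{LR,JLS,DS} rest on a fourth moment of the coefficients and lose a factor $X^\eps$. Here we remove this loss from the main theorem of \cite{DS}, by a method which uses no higher moments.

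\subsection{Results on elliptic cusp forms}
Throughout, $\kappa=\lambda+\frac12$ with an integer $\lambda\ge1$, and $4\mid N$. Let $\mathcal U_\kappa(N)\subseteq S_\kappa(\Gamma_1(N))$ be the span of the unary theta series, which is zero unless $\kappa=\frac32$, and let $S^*_\kappa(\Gamma_1(N))$ be its orthogonal complement. For $f=\sum a_f(n)e(nz)$ we use the counting functions of \cite{DS}. Thus $\mathscr N_f(X;M)$ is the number of $n\in[X,MX]$ with $a_f(n)\ne0$, and $\mathscr S_f(X;M)$ is the number of sign changes in the sequence of these non-zero coefficients. A superscript $\flat$ restricts $n$ to square-free integers prime to $N$.

\begin{thm}\label{th:main}
Let $f\in S_\kappa(\Gamma_1(N))\setminus\mathcal U_\kappa(N)$ have real Fourier coefficients, and let $M>1$. Then for all sufficiently large $X$,
\[
\mathscr S_f(X;M)\asymp\mathscr N_f(X;M)\asymp X .
\]
More generally, fix $J\ge2$ and $\eps_1,\dots,\eps_J\in\{\pm1\}$. For every large $X$ there is a positive integer $b\ll1$ such that $\gg X$ integers $n$ satisfy
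\[
n+jb\in[X,MX],\qquad \sgn a_f(n+jb)=\eps_j\qquad(1\le j\le J).
\]
The implied constants depend on $f$, $M$ and $J$.
\end{thm}

Integral weights and theta series are settled in \cite[Theorem 1.1 and \S4]{DS}. So now $\mathscr S_f(X;2)\asymp\mathscr N_f(X;2)$ for \emph{every} non-zero cusp form on $\Gamma_1(N)$ with real coefficients. We deduce Theorem~\ref{th:main} from the following result, in which the coefficients may be complex.

\begin{thm}\label{th:nv}
Let $f\in S_\kappa(\Gamma_1(N))$, and suppose that $a_f(n_0)\neq0$ for some non-square $n_0$ prime to $N$. Then $\mathscr N^\flat_f(X;M)\gg_{f,M}X$ for every $M>1$ and all sufficiently large $X$.
\end{thm}

The hypothesis is clearly necessary. For $f\in S_\kappa^*(\Gamma_1(N))$ it follows from Hypothesis~H of \cite{DS}, by Lemma~\ref{le:nonsquare}. Table~\ref{tab} compares Theorem~\ref{th:main} with the earlier bounds.

\begin{table}[ht]
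\centering\footnotesize
\begin{tabular}{lll}
\toprule
&Forms&Sign changes\\
\midrule
\cite{LR}&eigenforms in the plus space of level $4$&$\gg X^{1-\eps}$, and $\gg X$ under GRH\\
\cite{JLS}&plus space, $N/4$ odd and square-free&$\gg X^{1-\eps}$\\
\cite{DS}&all $f\notin\mathcal U_\kappa(N)$, some $M=M_f$&$\gg X^{1-\eps}$\\
Theorem \ref{th:main}&all $f\notin\mathcal U_\kappa(N)$, every $M>1$&$\asymp X$\\
\bottomrule
\end{tabular}
\smallskip
\caption{Sign changes in half-integral weight.}\label{tab}
\end{table}

The earlier bounds in the table hold also for $\mathscr S_f^\flat$. Our sign changes occur at integers with a bounded square factor, and we do not prove $\mathscr S_f^\flat(X;M)\gg X$.

As for non-vanishing, Ono and Skinner \cite{OS} found $\gg X/\log X$ non-vanishing quadratic twists of any newform of even weight and trivial character. Positive proportions were obtained in special families, for example in \cite{Ja,KL}. A recent preprint of OpenAI \cite{OAI} proves Goldfeld's conjecture for elliptic curves over $\Q$, which concerns certain eigenforms of weight $\frac32$; see also \cite{BT}. None of these results is used below.

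\subsection{Outline of the proofs}
We may assume that $f$ has integer coefficients. For square-free $d$, let $w(f_d)$ be the least $2$-adic valuation of $a_f(dm)$ over non-squares $m$ prime to $Nd$. Since $\theta\equiv1\pmod2$, the parity of $2^{-w(f_d)}a_f(dm)$ is governed by Frobenius elements. This is the idea of \cite{OS}. For each $d$ it gives many non-zero coefficients, and our problem is uniformity in $d$.

In Section~\ref{se:two} we prove two identities describing how this parity ramifies at the primes dividing $d$. In Section~\ref{se:types} we sort the primes into finitely many types, and show that the parity function is simple when $d$ minimises $w(f_d)$ among integers with the same types of prime factors. Extremal valuations, and rules for contracting and deleting primes by means of Hecke traces, are also central in \cite{OAI}. There the valuations are normalised by estimates coming from Selmer groups and Euler systems. We need no such input, because we never determine the minimum.

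Sections~\ref{se:exchange}--\ref{se:end} show that a random $d$ is a minimiser with probability bounded below, even when the symbols $\leg mp$, $p\mid d$, are prescribed at random. We reveal the primes of $d$ one at a time, in the spirit of the Markov model for Selmer ranks in \cite{KMR}.

Finally, in Section~\ref{se:signs} the Hecke relations provide exponents $e$ for which $a_f(np^{2e})$ has the sign of $\leg np a_f(n)$, and we choose $p$ to produce the required pattern. The Hecke relations were already combined with \cite{OS} in \cite{LR}, to find coefficients of each sign.

\subsection{Applications of Theorem \ref{th:main}}
As the level is arbitrary, the theorem applies to the part of $f$ supported on any arithmetic progression, provided that this part is not a combination of unary theta series.

Next let $Q_1,Q_2$ be positive definite integral quadratic forms in an odd number $\ge3$ of variables, with $\theta_{Q_1}\ne\theta_{Q_2}$. Suppose that they lie in the same genus and, if they are ternary, in the same spinor genus. Then $\theta_{Q_1}-\theta_{Q_2}$ is a cusp form orthogonal to the unary theta series (see \cite{SP}). Hence the difference $r_{Q_1}(n)-r_{Q_2}(n)$ of the representation numbers changes sign $\gg X$ times in $[X,2X]$.

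\subsection{Results on Siegel cusp forms}
In even degree, \cite[Theorem 1.4]{DS} gives $X^{1-\eps}$ odd square-free discriminants which carry a non-zero coefficient. We obtain the correct order.

\begin{thm}\label{th:siegel}
Let $n\ge 2$ be even, and let $F\ne0$ be a Siegel cusp form of degree $n$, level one and weight $k\ge(n+3)/2$. For every $M>1$ and all large $X$, there are $\gg_{F,M}X$ odd square-free $m\in[X,MX]$ such that $a_F(T)\ne0$ for some $T$ with $\det(2T)=m$.
\end{thm}

\section{Notation and preliminaries}
The letters $p,q,u,\varpi$ denote primes, $v$ is the $2$-adic valuation, and $\theta=\sum_{n\in\Z}e(n^2z)$. Besides the usual operators $U_t$ and $V_t$ we use, for odd $p$,
\[
\Pi_p^\pm h=\sum_{(\frac mp)=\pm1}a_h(m)e(mz),\qquad
A_ph=\sum_{p\nmid m}a_h(pm)e(mz),\qquad A_p^\pm=\Pi_p^\pm A_p .
\]
Operators at different primes commute, up to a change of the signs $\pm$.

\subsection{Half-integral weight}
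We refer to \cite{Sh,SS,Ci} for the following facts. For $p\nmid N$ put $B_p=\leg{-1}p^\lambda p^{\lambda-1}\langle p\rangle$. On $S_\kappa(\Gamma_1(N))$ one has
\begin{equation}\label{eq:hecke}
a_{T(p^2)h}(m)=a_h(p^2m)+\leg mp a_{B_ph}(m)+p\,a_{B_p^2h}(m/p^2).
\end{equation}
These operators are simultaneously diagonalisable. Each system of eigenvalues on $S_\kappa^*$ is that of a cuspidal newform of weight $2\lambda$ and level dividing $N$. On $\mathcal U_\kappa(N)$ the eigenvalues have the shape $\psi(p)(1+p)$. For odd $p$, the operators $U_p$ and $V_p$ multiply the level by $p$ and the nebentypus by $\leg{4p}{\cdot}$, while $\Pi_p^\pm$ multiplies the level by a power of $p$ and preserves the nebentypus. They commute with $T(q^2)$ for $q\nmid Np$.

Multiplication by $\theta$ identifies $S_\kappa(\Gamma_1(N))$ with the space of $Y\in S_{\lambda+1}(\Gamma_1(N))$ such that $Y^2\in\theta^2S_{2\kappa}(\Gamma_1(N))$. This space is stable under $\operatorname{Aut}(\mathbb C)$, and $(\langle p\rangle h)\theta=\pm\langle p\rangle(h\theta)$. So, as in integral weight \cite[\S12]{DI}, there is a basis with integer coefficients, and $\langle p\rangle$ and $T(p^2)$ preserve integrality. Comparing coefficients gives, for integral $h$,
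\begin{equation}\label{eq:square}
U_ph+V_pB_ph\equiv T_p(h\theta),\qquad T(p^2)h\equiv T_p^2(h\theta)\pmod 2 .
\end{equation}

\begin{lem}\label{le:nonsquare}
Let $f\in S_\kappa^*(\Gamma_1(N))$ and $t\mid N^\infty$. If $a_f(tm)\ne0$ for some $m$ prime to $N$, then this holds for some non-square $m$ prime to $N$.
\end{lem}
\begin{proof}
Write $a_f(n)=c_f(n)n^{(\kappa-1)/2}$. The Rankin--Selberg method, applied to the non-zero cusp form $\sum_{(m,N)=1}a_f(tm)e(mz)$, gives $\sum_{m\le x,\,(m,N)=1}|c_f(tm)|^2\gg x$. By \eqref{eq:hecke} and Deligne's bound, the squares contribute $O(x^{1/2+\eps})$.
\end{proof}

\subsection{Integral weight}
For $d$ prime to $N$, let $G_d$ be the Galois group of the maximal extension of $\Q$ unramified outside $Nd\infty$. Functions on $G_d$ are also viewed as functions on $G_{d'}$ for $d\mid d'$. We write $F_q$ for an arithmetic Frobenius at $q$. A \emph{local pair} $(\tau,F)$ at $p$ consists of an inertia element and a Frobenius in one decomposition group at $p$. Define the homomorphism $\iota_p$, with values in $\F_2$, by $(-1)^{\iota_p(F_q)}=\leg qp$. On a tuple, $\iota_p$ is the sum of its values on the entries.

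Consider $S_{\lambda+1}(\Gamma_1(N'))$, where $N'$ has the same prime factors as $Nd$. Let $\T$ be the $\Z_2$-algebra generated by the $T_q$ and $\langle q\rangle$ with $q\nmid N'$. It preserves the forms with coefficients in $\Z_2$. By Chebotarev's theorem, the traces and determinants of Deligne's representations give continuous maps $t,D\colon G_d\to\T$ with $t(F_q)=T_q$ and $D(F_q)=q^\lambda\langle q\rangle$. They satisfy the trace identities of $2\times2$ matrices, such as
\begin{equation}\label{eq:CH}
t(\alpha)t(\beta)=t(\alpha\beta)+D(\beta)t(\alpha\beta^{-1}).
\end{equation}
By \eqref{eq:CH}, the ideal generated by the traces is spanned by the elements $D(\beta)t(\gamma)$, and hence by products of one or two traces. This ideal contains $T_m$ for every non-square $m$ prime to $N'$, since $T_q$ divides $T_{q^e}$ for odd $e$.

For $Y$ with coefficients in $\Z_2$ and $r\ge1$, let $\ell[Y](\gamma_1,\dots,\gamma_r)\in\F_2$ be the first coefficient of $t(\gamma_1)\cdots t(\gamma_r)Y$ modulo $2$. This locally constant function is determined by
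\[
\ell[Y](F_{q_1},\dots,F_{q_r})\equiv a_Y(q_1\cdots q_r)\pmod2
\]
for distinct primes $q_i$ outside any given finite set.

\begin{lem}\label{le:local}
Let $p\nmid N'$, let $Y\in S_{\lambda+1}(\Gamma_1(N')\cap\Gamma_0(p))$, and let $(\tau,F)$ be a local pair at $p$.

\textup{(i)} $\bigl(t(\gamma\tau)-t(\gamma)\bigr)Y=\bigl(t(F^{-1}\gamma\tau)-t(F^{-1}\gamma)\bigr)U_pY$ for all $\gamma$.

\textup{(ii)} If $\iota_p(\tau)=1$, then $t(\tau)\Pi_p^{\pm}Y=2\Pi_p^{\mp}Y$.
\end{lem}
\begin{proof}
We may assume that $Y$ belongs to a single newform, with representation $\rho$. If the level of the newform is prime to $p$, then $\rho(\tau)=1$ and both sides of (i) vanish. Otherwise $U_pY=aY$ with $a\ne0$. By local--global compatibility \cite{Ca}, $\rho(\tau)=\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)$ and $\rho(F)=\left(\begin{smallmatrix}pa&*\\0&a\end{smallmatrix}\right)$ in some basis. Thus $(\rho(\tau)-1)\rho(F)^{-1}=a^{-1}(\rho(\tau)-1)$, which gives (i).

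In both cases $\operatorname{tr}\rho(\tau)=2$. The forms $(\Pi_p^++\Pi_p^-)Y$ and $(\Pi_p^+-\Pi_p^-)Y$ belong to $\rho$ and $\rho\otimes\leg{\cdot}p$. So $t(\tau)$ acts on them by $2$ and $-2$, which gives (ii).
\end{proof}

\section{Fourier coefficients modulo powers of $2$}\label{se:two}
From here to the end of Section~\ref{se:end}, $f$ is as in Theorem~\ref{th:nv}. Write $f=\sum c_if_i$, where the $f_i$ have integer coefficients and the $c_i$ are linearly independent over $\Q$. Then $a_{f_i}(n)\ne0$ implies $a_f(n)\ne0$. So we may assume that $f$ has integer coefficients. Enlarging $N$ without changing its prime factors, we may also assume that $f$ is supported on integers prime to $N$.

Let $d$ be square-free and prime to $N$. A \emph{descendant of index $d$} is a form obtained from $f$ by applying one of $A_p,A_p^+,A_p^-$ for each $p\mid d$. We write $f_d=(\prod_{p\mid d}A_p)f$. For a descendant $h$ put
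\[
w(h)=\min\{v(a_h(m)):\ m\text{ is not a square}\}.
\]
By hypothesis $w(f)<\infty$. Proposition~\ref{pr:rules} will show inductively that $w(h)$ is always finite.

\subsection{The field $K$}
Let $\T_\kappa$ be the $\Z_2$-algebra generated by the $T(q^2)$ on $S_\kappa(\Gamma_1(N))$. Each system of eigenvalues is the trace of a two-dimensional representation of $G_1$. Hence there is a continuous map $t_\kappa\colon G_1\to\T_\kappa$ with $t_\kappa(F_q)=T(q^2)$ and $t_\kappa(1)=2$. In particular any finite set of the generators can be omitted. Choose a finite Galois extension $K_0/\Q$, containing $\Q(\zeta_N)$ and unramified outside $N\infty$, such that $t_\kappa(x)\in2\T_\kappa$ whenever $x$ fixes $K_0$.

Let $K$ be the maximal Galois extension of $K_0$ of exponent dividing $4$ which is unramified outside $N\infty$. Its Galois group over $K_0$ is a pro-$2$ group, finitely generated by Hermite's theorem. It is finite, since finitely generated groups of exponent $4$ are finite \cite{Sa}. Put
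\[
\Gamma=\operatorname{Gal}(K/\Q),\qquad H=H_d=\ker(G_d\to\Gamma),\qquad \mathcal V_d=H/H^2,
\]
where $H^2$ is the closed subgroup generated by squares. The definition of $K$ gives:
\begin{equation}\label{eq:gen}
\parbox{0.8\textwidth}{$H_d$ is topologically generated by the inertia groups at the primes dividing $d$, together with the fourth powers of the elements fixing $K_0$.}
\end{equation}
The group $\mathcal V_1$ is finite, and each inertia group at $p\mid d$ has image of order at most $2$ in $\mathcal V_d$. Hence $|\mathcal V_d|\le2^{|\Gamma|\omega(d)}|\mathcal V_1|$. For $\sigma\in\Gamma$ we write $\sigma H$ for the coset above $\sigma$, and $H^{(\sigma)}$ for the inverse image of $\langle\sigma\rangle$.

\subsection{The parity function}
\begin{lem}\label{le:ell}
Let $h$ be a descendant of index $d$ with $w=w(h)<\infty$. There is a unique locally constant $\F_2$-valued function $\ell=\ell_h$ on non-empty tuples from $G_d$ such that
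\[
\ell(F_{q_1},\dots,F_{q_r})\equiv2^{-w}a_h(q_1\cdots q_r)\pmod2
\]
for all distinct $q_i\nmid Nd$. It is symmetric, is a class function of each entry, and is non-zero on some tuple of length $1$ or $2$. For all $\alpha,\beta,\gamma$, and all $x$ fixing $K_0$,
\begin{gather}
\ell(\alpha\beta\gamma)+\ell(\alpha\gamma\beta)=\ell(\alpha,\beta\gamma)+\ell(\beta,\alpha\gamma)+\ell(\gamma,\alpha\beta)+\ell(\alpha,\beta,\gamma),\label{eq:six}\\
\ell(\gamma x,x)=\ell(\gamma x^2)+\ell(\gamma),\qquad \ell(\gamma x^4)=\ell(\gamma).\label{eq:sq}
\end{gather}
These identities persist if the same further entries are appended to every term.
\end{lem}
\begin{proof}
For an auxiliary prime $\varpi\nmid Nd$, the form $g_\varpi=2^{-w}\Pi_\varpi^-h$ is integral. Put $\ell_\varpi=\ell[g_\varpi\theta]$. By Chebotarev's theorem, $\ell_\varpi=\ell_{\varpi'}$ on tuples with $\iota_\varpi=\iota_{\varpi'}=1$. Define $\ell$ at a tuple from $G_d$ as the value of $\ell_\varpi$ at any lift to $G_{d\varpi}$ with $\iota_\varpi=1$. Two such lifts differ by elements of the group generated by inertia at $\varpi$. They can be lifted to $G_{d\varpi\varpi'}$ so that this remains true and $\iota_{\varpi'}=1$. As $\ell_{\varpi'}$ is unramified at $\varpi$, the definition depends neither on the lift nor on $\varpi$. Thus $\ell_\varpi=\iota_\varpi\cdot\ell$ for every $\varpi$, and the stated congruence follows.

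Take a non-square $m$ with $v(a_h(m))=w$, and $\varpi$ with $\leg m\varpi=-1$. The first coefficient of $T_m(g_\varpi\theta)$ is odd, and $T_m$ is a combination of products of one or two traces. So $\ell$ is non-zero in length $1$ or $2$.

It suffices to check the identities for $\ell_\varpi$, because $\iota_\varpi$ takes the same value on all the terms of each. Now \eqref{eq:six} is a trace identity. If $x$ fixes $K_0$, then $D(x)$ fixes $g_\varpi\theta$ modulo $2$, since the operators applied to $f$ change the nebentypus only by quadratic characters. So \eqref{eq:CH} gives the first part of \eqref{eq:sq}. If $q\nmid Nd\varpi$ splits in $K_0$, then $T(q^2)\in2\T_\kappa$, whence $T(q^2)g_\varpi\equiv0\pmod 2$. By \eqref{eq:square} we get $\ell(\gamma x^2,x,x)=0$. By the first part of \eqref{eq:sq}, the left side equals $\ell(\gamma x^4)+\ell(\gamma)$.
\end{proof}

We write $\ell_h(\gamma,\cdot)$ for the function $\bd\mapsto\ell_h(\gamma,\bd)$ on \emph{non-empty} tuples. Note that $\ell_h(1,\cdot)=0$ by \eqref{eq:sq}. Call a prime $p\nmid Nd$ \emph{flat} for $h$ if $\ell_h(F_p,\cdot)\ne0$, and \emph{steep} otherwise. If $\ell_h(\gamma,\cdot)\neq0$, there are infinitely many flat primes with Frobenius in any given neighbourhood of $\gamma$. A prime is \emph{split} if it splits completely in $K$.

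\subsection{Two identities for inertia}
\begin{prop}\label{pr:rules}
Let $h$ be as in Lemma~\ref{le:ell}, let $p\nmid Nd$, and let $(\tau,F)$ be a local pair at $p$.

\textup{(i)} If $p$ is flat, then $w(A_ph)=w(A_p^\pm h)=w(h)$, and $\ell_{A_ph}=\ell_h(F,\cdot)$ is unramified at $p$.

\textup{(ii)} If $p$ is steep, then $w(A_ph)=w(h)+1$, and for every $\gamma$ and every (possibly empty) tuple $\bd$,
\begin{equation}\label{eq:key}
\ell_{A_ph}(\gamma\tau,\bd)+\ell_{A_ph}(\gamma,\bd)=\iota_p(\tau)\,\ell_h(\gamma F,\bd).
\end{equation}

\textup{(iii)} We have $w(A_p^\eps h)=w(A_ph)$ for at least one sign $\eps$. If this fails for a sign $\eps$, then there are infinitely many split $q$ with $w(A_qA_p^\eps h)=w(A_ph)+1$.
\end{prop}
\begin{proof}
(i) Always $w(A_p^\pm h)\ge w(A_ph)\ge w(h)$. The claims about $A_ph$ follow from Lemma~\ref{le:ell}. As $\ell_{A_ph}$ is unramified at $p$, both values of $\iota_p$ occur on its support. This gives the claim about $A_p^\pm h$.

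(ii) Take $\varpi\nmid Ndp$ with $\leg p\varpi=1$, and put $g=g_\varpi$. Its level $N'$ is prime to $p$. Let $y=U_pg+V_pB_pg$. This form is supported on integers $m$ prime to $N'$ with $\leg m\varpi=-1$. By \eqref{eq:square}, $a_y(m)$ is congruent to the first coefficient of $T_mT_p(g\theta)$. This is even, because $m$ is not a square and $p$ is steep. Therefore
\begin{equation}\label{eq:even}
y\equiv T_p(g\theta)\equiv0,\qquad T(p^2)g\equiv0\pmod2 .
\end{equation}
Varying $\varpi$ shows that $w(A_ph)\ge w(h)+1$.

Now let $Y(z)=\frac12y(z)\theta(pz)$. The two quadratic characters at $p$ cancel, so $Y$ is an integral form on $\Gamma_1(N')\cap\Gamma_0(p)$. Moreover $U_pY=\frac12(U_{p^2}g+B_pg)\theta$. By \eqref{eq:hecke}, for $p\nmid m$,
\[
a_{U_pY}(m)\equiv a_{g'}(m)+\tfrac12\Bigl(1-\leg mp\Bigr)a_{B_pg}(m)\pmod 2,\qquad g'=\tfrac12T(p^2)g .
\]
In other words, $\ell[U_pY]=\ell[g'\theta]+\iota_p\cdot\ell[D(F)(g\theta)]$. Both $g'\theta$ and $g\theta$ have level prime to $p$. Hence Lemma~\ref{le:local}(i) gives
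\[
\ell[Y](\gamma\tau,\bd)+\ell[Y](\gamma,\bd)=\iota_p(\tau)\,\ell[D(F)(g\theta)](F^{-1}\gamma,\bd)=\iota_p(\tau)\,\ell[g\theta](\gamma F,\bd).
\]
The last step uses \eqref{eq:CH} and \eqref{eq:even}. The right side is non-zero for some $\tau,\gamma,\bd$. So $\ell[Y]\ne0$, whence $w(A_ph)=w(h)+1$ and $\ell[Y]=\iota_\varpi\cdot\ell_{A_ph}$. Since $\iota_\varpi(\tau)=\iota_\varpi(F)=0$, we obtain \eqref{eq:key}.

(iii) The first claim is clear. Let $\nu=w(A_ph)$, and suppose that $w(A_p^\eps h)>\nu$. Take $\iota_p(\tau)=1$ and $\varpi\nmid Ndp$, and apply Lemma~\ref{le:local}(ii) to $(\Pi_\varpi^-U_ph)(z)\theta(pz)$. This gives
\[
t(\tau)\Bigl(2^{-\nu-1}(\Pi_\varpi^-A_p^\eps h)(z)\,\theta(pz)\Bigr)=2^{-\nu}(\Pi_\varpi^-A_p^{-\eps}h)(z)\,\theta(pz).
\]
The form in brackets is integral, and so is the right side, whose function $\ell[\,\cdot\,]$ is non-zero. So for all large $q$ with Frobenius close enough to $\tau$, there is a square-free $m>1$ prime to $q$ with $v(a_{A_p^\eps h}(qm))=\nu+1$. Such $q$ are split, since $\tau\in H$.
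\end{proof}

\section{Proof of Theorem \ref{th:nv}: setting up the extremal problem}\label{se:types}
The \emph{type} of a prime $p\nmid N$ is its Frobenius class in $\Gamma$. We write $[\gamma]$ for the class in $\Gamma$ of an element $\gamma$. Let $\kk(d)$ be the multiset of the types of the primes dividing $d$. For a multiset $\kk$ of types put
\[
W(\kk)=\min_{\kk(d)=\kk}w(f_d),\qquad \gn(\kk)=|\kk|-W(\kk).
\]
We call $\gn(\kk)$ the \emph{gain}, and call $d$ \emph{optimal} if $w(f_d)=W(\kk(d))$.

\begin{lem}\label{le:moves}
Let $h$ be a descendant of index $d$, and let $(\tau,F)$ be a local pair at $u\nmid Nd$.

\textup{(i) (Merging)} If $\ell_{A_uh}(\gamma\tau,\cdot)\ne\ell_{A_uh}(\gamma,\cdot)$, then $w(A_{q}h)=w(A_uh)-1$ for infinitely many $q$ of type $[\gamma F]$.

\textup{(ii) (Splitting)} If $q\nmid Nd$ has type $[\gamma F]$, then $w(A_{q'}A_uh)\le w(A_qh)+1$ for infinitely many $q'$ of type $[\gamma]$.
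\end{lem}
\begin{proof}
(i) The prime $u$ must be steep, and then $\ell_h(\gamma F,\cdot)\ne0$ by \eqref{eq:key}. Take $q$ flat.

(ii) If $q$ is steep or $u$ is flat, every $q'$ works. Otherwise change $\gamma$ within its coset of $H$ so that $\gamma F$ is a Frobenius at $q$ in $G_d$, and take $\iota_u(\tau)=1$. By \eqref{eq:key}, one of $\ell_{A_uh}(\gamma,\cdot)$ and $\ell_{A_uh}(\gamma\tau,\cdot)$ is non-zero. So we can take $q'$ flat for $A_uh$.
\end{proof}

Call a descendant $h$ \emph{rigid} if $\ell_h(x,\cdot)=0$ for all $x\in H$.

\begin{lem}\label{le:gain}
If $d$ is optimal, then $f_d$ is rigid. Moreover, for all $\kk$ and all $\sigma,\sigma'\in\Gamma$,
\[
\gn(\kk+[1])=\gn(\kk)\le\gn(\kk+[\sigma]),\qquad \gn(\kk+[\sigma\sigma'])\le\gn(\kk+[\sigma]+[\sigma']).
\]
\end{lem}
\begin{proof}
Let $x\in H$, and let $(\tau,F)$ be a local pair at $u\mid d$. If $\ell_{f_d}(x\tau,\cdot)\ne\ell_{f_d}(x,\cdot)$, merging replaces $u$ by a prime of the same type $[xF]$ and lowers $w$. This contradicts optimality. By \eqref{eq:gen} and \eqref{eq:sq}, we get $\ell_{f_d}(x,\cdot)=\ell_{f_d}(1,\cdot)=0$. So split primes are steep for $f_d$, and $W(\kk+[1])=W(\kk)+1$. The two inequalities follow from $w(A_ph)\le w(h)+1$ and from splitting.
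\end{proof}

Let $\Delta(h)$ be the sum of the Haar measures of the supports of $\ell_h$ in $G_d$ and in $G_d\times G_d$.

\begin{lem}\label{le:rigid}
Let $h$ be rigid of index $d$, and put $\ell=\ell_h$. Then $\ell$ factors through $G_d/H^2$ in each entry. The functions $x\mapsto\ell(\alpha x,\beta x,\bd)$ and $x\mapsto\ell(\alpha x\beta x^{-1},\bd)$ are affine on $\mathcal V_d$. Finally $\Delta(h)\ge c_12^{-\omega(d)}$, where $c_1>0$ depends only on $f$.
\end{lem}
\begin{proof}
The first claim follows from \eqref{eq:sq}. We suppress $\bd$. Applying \eqref{eq:six} to $\alpha x,\beta,x^{-1}$ and using rigidity, we get
\[
\ell(\alpha x\beta x^{-1})+\ell(\alpha\beta)=\ell(\alpha x,\beta x)+\ell(\alpha,\beta).
\]
Call this value $L_x(\alpha,\beta)$. The left side shows that $L_{xy}(\alpha,\beta)=L_x(\alpha,y\beta y^{-1})+L_y(\alpha,\beta)$. The right side shows that $L_x(\alpha,y\beta y^{-1})=L_x(\alpha,\beta)$, since $x$ and $y$ commute modulo $H^2$. So $L_x$ is additive in $x$.

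Let $\mathcal V'=\sum_{\sigma\in\Gamma}(\sigma-1)\mathcal V_d$. Conjugate inertia groups have the same image in $\mathcal V_d/\mathcal V'$, so this group has order at most $2^{\omega(d)}|\mathcal V_1|$. Fix a lift $\tilde\sigma\in G_d$ of each $\sigma$. The map $(x_\sigma)\mapsto y=\prod_\sigma\tilde\sigma^{-1}x_\sigma\tilde\sigma x_\sigma^{-1}$ is a homomorphism from $\mathcal V_d^{\Gamma}$ onto $\mathcal V'$. Suppose that $\ell(\delta)=1$. Then $\ell(\delta y)$ is affine in each $x_\sigma$ and not identically zero. So it equals $1$ for a proportion at least $2^{-|\Gamma|}$ of the $y\in\mathcal V'$, which gives the bound. If instead $\ell(\delta,\delta')=1$, the same holds for $\ell(\delta y,\delta')$. For each such $y$, we have $\ell(\delta yx,\delta'x)=1$ for at least half of the $x\in\mathcal V_d$. Again the bound follows.
\end{proof}

\section{Proof of Theorem \ref{th:nv}: exchanging primes}\label{se:exchange}
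Call $\kk$ \emph{reduced} if every proper submultiset has smaller gain. Fix a large $X$. A square-free $d$ with all prime factors at most $X$ is \emph{$\kk$-extendable} if there is an $e$, with all prime factors greater than $X$, such that $de$ is optimal and $\kk(de)=\kk$. For $Z\subseteq\sigma H$, let $\mu(Z)$ denote its measure relative to $\sigma H$.

\begin{prop}\label{pr:exchange}
Let $\kk$ be reduced. Then $1$ is $\kk$-extendable. Suppose that $d$ is $\kk$-extendable, and that $[\sigma]$ occurs at least $m$ times in $\kk-\kk(d)$. Then there is a union $Z\subseteq\sigma H_d$ of cosets of $H_d^2$, with $\mu(Z)\le2^{-m}$, such that $dp$ is $\kk$-extendable whenever $p\le X$, $p\nmid Nd$ and $p$ has a Frobenius in $\sigma H_d\setminus Z$.
\end{prop}
\begin{proof}
Let $n$ be optimal with $\kk(n)=\kk$, and let $q\mid n$. Since $\kk$ is reduced,
\[
w(f_{n/q})\ge W(\kk(n/q))\ge W(\kk)=w(f_n)\ge w(f_{n/q}).
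\]
So $n/q$ is optimal, and $q$ is flat for $f_{n/q}$. We may replace $q$ by any flat prime of the same type. Doing so for each $q$ in turn shows that $1$ is extendable. Also $\ell_{f_n}$ is unramified at every $q\mid n$. By \eqref{eq:gen} and \eqref{eq:sq}, it is $H$-invariant in each entry.

We now use induction on $m$, for all reduced $\kk$ at once. For $m=0$ take $Z=\sigma H$. Let $m\ge1$, let $n=de$ be as in the definition, and choose $q\mid e$ of type $[\sigma]$. Put
\[
\Phi(\gamma)=\ell_{f_{n/q}}(\gamma,\cdot)\qquad(\gamma\in\sigma H).
\]
If $\Phi(F_p)\ne0$, then $np/q$ is optimal, so $dp$ is extendable. By the first paragraph and Chebotarev's theorem, each $\Phi(\gamma)$ is $H$-invariant in each entry. Thus $\Phi(\gamma x)(\delta,\bd)=\ell_{f_{n/q}}(\gamma x,\delta x,\bd)$ for $x\in H$. Since $f_{n/q}$ is rigid, Lemma~\ref{le:rigid} shows that $\Phi(\gamma x)=\Phi(\gamma)+L(x)$, with $L$ additive and independent of $\gamma\in\sigma H$. If $L=0$, then $\Phi$ is a non-zero constant and we take $Z=\emptyset$.

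Otherwise, by \eqref{eq:gen} and \eqref{eq:sq}, $L(\tau)\ne0$ for a local pair $(\tau,F)$ at some $u\mid n/q$. Choose $u\mid e$ if possible. Merging gives $q'>X$ of type $[\sigma F]$ such that $n'=nq'/(qu)$ has $w(f_{n'})=W(\kk)-1$.

\emph{Case 1: $u\mid e$.} For any $p$ of type $[\sigma]$, split $q'$ into $p$ and a large prime of type $[F]$. The result is optimal and has types $\kk$. So we take $Z=\emptyset$.

\emph{Case 2: $u\mid d$.} Then $\Phi$ is a function on $\sigma H_d$, by the choice of $u$. Put $\kk'=\kk(n')$. We have $\gn(\kk')\ge\gn(\kk)$, and Lemma~\ref{le:gain} gives equality. So $n'$ is optimal. By the same lemma, the gain of a proper submultiset of $\kk'$ is at most that of a proper submultiset of $\kk$. Hence $\kk'$ is reduced. The induction hypothesis for $\kk'$, $d/u$ and $m-1$ gives a set $Z'\subseteq\sigma H_{d/u}$. If $F_p\notin Z'$, then $m\ge2$, and $dp/u$ has an optimal extension containing a large prime of type $[\sigma F]$. Split that prime into $u$ and a large prime of type $[\sigma]$. This shows that $dp$ is $\kk$-extendable.

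We may therefore take for $Z$ the set of $\gamma\in\sigma H_d$ above $Z'$ with $\Phi(\gamma)=0$. The inverse image of $Z'$ is stable under $\gamma\mapsto\gamma\tau$, whereas $\Phi(\gamma\tau)\ne\Phi(\gamma)$. Hence $\mu(Z)\le\frac12\mu(Z')\le2^{-m}$.
\end{proof}

\section{Proof of Theorem \ref{th:nv}: prescribing the Legendre symbols}\label{se:symbols}
Fix an arbitrary multiset $\kk$, and put $\gn=\gn(\kk)$. A descendant $h$ of index $n$ is \emph{tight} if $w(h)\le\omega(n)-\gn$.

In this section $h$ has index $d$, with all prime factors at most $X$, and $p,p_1,p_2,\dots$ are distinct primes at most $X$ not dividing $Nd$. For $\sigma\in\Gamma$, let $s_\sigma(h)$ be the least $s\ge0$ such that $A_{q_1}\cdots A_{q_s}h$ is tight for some distinct $q_i>X$, where $q_1$ has type $[\sigma^j]$ for some $j$ and $q_2,\dots,q_s$ are split. Thus $s_\sigma\le s_1$, and $s_\sigma(h)=0$ if and only if $h$ is tight.

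\begin{lem}\label{le:lip}
\textup{(i)} We have $s_\sigma(A_p^\pm h)\le s_\sigma(h)+1$ for both signs, and $s_\sigma(A_p^\pm h)\le s_\sigma(h)$ for at least one.

\textup{(ii)} If $p_1,\dots,p_{|\Gamma|}$ have type $[\sigma]$, then $s_1(A_{p_{|\Gamma|}}^\pm\cdots A_{p_1}^\pm h)\le s_\sigma(h)+|\Gamma|$ for all choices of signs.
\end{lem}
\begin{proof}
The operator $A_p$ preserves tightness, so (i) follows from Proposition~\ref{pr:rules}(iii). For (ii), let $q_1$ have type $[\sigma^j]$ with $0<j<|\Gamma|$. Split $q_1$ into $p_1$ and a large prime of type $[\sigma^{j-1}]$. This preserves tightness, and imposing the sign at $p_1$ costs at most one more split prime. Repeat until $j=0$, and then use (i).
\end{proof}

\begin{prop}\label{pr:drift}
Suppose that $1\le s=s_\sigma(h)<\infty$ and $\kk(d)\subseteq\kk$. If $\sigma\ne1$, suppose also that $[\sigma]$ occurs at least $|\Gamma|$ times in $\kk-\kk(d)$. Then there are unions $U,Z\subseteq\sigma H_d$ of cosets of $H_d^2$, with $\mu(Z)\le\mu(U)$, such that for any Frobenius $F\in\sigma H_d$ at $p$ and both signs,
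\[
F\in U\ \Longrightarrow\ s_\sigma(A_p^\pm h)\le s-1,\qquad F\notin Z\ \Longrightarrow\ s_\sigma(A_p^\pm h)\le s .
\]
If $\sigma=1$, then $\mu(U)\ge\frac14$.
\end{prop}
\begin{proof}
Take $q_1,\dots,q_s$ as in the definition, and put $b=A_{q_2}\cdots A_{q_s}h$. Since $A_{q_1}b$ is tight and $b$ is not, $w(b)=\omega(d)+s-\gn$. We claim that
\begin{equation}\label{eq:two}
\ell_b(\gamma,x,\cdot)=0\qquad(\gamma\in H^{(\sigma)},\ x\in H).
\end{equation}
Otherwise $w(A_qA_{q'}b)=w(b)$ for some $q$ of type $[\sigma^j]$, $0\le j<|\Gamma|$, and some split $q'$. The index of this descendant has $\omega(d)+s+1$ prime factors, so its types have gain greater than $\gn$. But by Lemma~\ref{le:gain} this gain is at most $\gn(\kk(d)+j[\sigma])\le\gn$.

Let $\widetilde U=\{\gamma\in H^{(\sigma)}:\ell_b(\gamma,\cdot)\ne0\}$. This set is non-empty, since $q_1$ is flat for $b$. By \eqref{eq:sq} and \eqref{eq:two}, it is a union of cosets of $H^2$. It is also stable under inertia at each $q_i$, $i\ge2$. Indeed, otherwise merging would replace $q_i$ by a prime of some type $[\sigma^j]$ and make $b$ tight, contradicting the minimality of $s$. So $\widetilde U$ may be viewed as a subset of $G_d/H_d^2$. Put
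\[
\Sigma=\{\gamma\in H^{(\sigma)}:\widetilde U\gamma=\widetilde U\},\qquad U=\widetilde U\cap\sigma H,\qquad Z=\Sigma\cap\sigma H .
\]
If $Z\ne\emptyset$, then the group $\Sigma$ maps onto $\langle\sigma\rangle$. Every coset of $\Sigma$ in $H^{(\sigma)}$ then meets $\sigma H$ in a set of measure $\mu(Z)$. As $\widetilde U$ contains such a coset, $\mu(Z)\le\mu(U)$.

If $F\in U$, then $p$ is flat for $b$, and both forms $A_p^\pm b$ are tight. Suppose next that $F\notin U\cup Z$. Then $p$ is steep for $b$, and there is a $\gamma\in H^{(\sigma)}\setminus\widetilde U$ with $\gamma F\in\widetilde U$. By \eqref{eq:key} there is a large $q$, with Frobenius close to $\gamma$ or to $\gamma\tau$, which is flat for $A_pb$. It is steep for $b$, as $\gamma\notin\widetilde U$. Hence $w(A_pA_qb)=w(b)+1=w(A_qb)$. So $p$ is flat for $A_qb$, and both forms $A_p^\pm A_qb$ are tight. This proves the two implications.

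Finally let $\sigma=1$. Choose $x_0\in H$, $\alpha$ and a possibly empty $\bd$ with $\ell_b(\alpha x_0,x_0,\bd)=1$. For $x\in H$ and $y\in H^2$ put
\[
Q(x)=\ell_b(\alpha x,x,\bd),\qquad\phi(y)=\ell_b(\alpha y,\bd)+\ell_b(\alpha,\bd).
\]
By \eqref{eq:sq} and \eqref{eq:two}, $\ell_b(\beta,x,\bd)$ depends only on $\beta$ and $x$ modulo $H^2$. Hence $Q$ is a function on $H/H^2$, and $\phi(yx^2)=\phi(y)+Q(x)$ by \eqref{eq:sq}. So $\phi$ is a homomorphism on $H^2$, invariant under conjugation by $H$. Thus $Q$ is the squaring map of the central extension $H/\ker\phi$ of $H/H^2$, which is a quadratic form. Since $Q(x_0)=1$, it is non-zero on at least a quarter of $H/H^2$. So $\mu(U)\ge\frac14$.
\end{proof}

\section{Proof of Theorem \ref{th:nv}: conclusion}\label{se:end}
Put $\xi=\log\log X$ and $y=\exp(\xi^3)$.

\subsection{Equidistribution of Frobenius elements}
We use the following zero-density estimate, which is contained in the case $\mathrm{GL}(1)$ of \cite{TZ}. For each number field $E$ there is a constant $c$ such that, for $Q,T\ge2$ and $\frac12\le\alpha\le1$, the $L$-functions of the primitive finite order Hecke characters of $E$ with conductor of norm at most $Q$ have in total $O_E((QT)^{c(1-\alpha)})$ zeros with $\Re\rho\ge\alpha$ and $|\Im\rho|\le T$.

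\begin{lem}\label{le:cheb}
There is a set $\mathcal B$ of square-free integers greater than $1$, depending only on $f$ and satisfying $\sum_{r\in\mathcal B}2^{\omega(r)}/r<\infty$, with the following property. Let $d$ be a product of at most $3\xi$ distinct primes $p\le X$, $p\nmid N$, and suppose that $d$ has no divisor in $\mathcal B$. Then every class function $\phi$ on $G_d/H_d^2$ with $|\phi|\le1$ satisfies
\[
\sum_{p\le x,\ p\nmid Nd}\phi(F_p)\log p=x\int\phi+O\Bigl(\frac x{\log X}\Bigr)\qquad(y\le x\le X^2).
\]
\end{lem}
\begin{proof}
The conjugacy class of $\gamma\in\sigma H$ in $H^{(\sigma)}/H^2$ is the coset of $\gamma$ modulo the commutator subgroup $(\sigma-1)\mathcal V_d$. Its indicator function is thus a combination of abelian characters, and it induces to a positive integer multiple of the indicator function of the class of $\gamma$ in $G_d/H^2$. Hence
\[
\phi=\sum_\chi c_\chi\operatorname{Ind}\chi,\qquad\sum_\chi|c_\chi|\le|G_d/H^2|\le(\log X)^{O(1)},
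\]
where the $\chi$ are Hecke characters of bounded order of subfields of $K$.

Consider all the characters that arise in this way as $d$ varies. Let $r(\chi)$ be the product of the primes $p\nmid N$ above which $\chi$ ramifies. That ramification is tame, so the conductor of $\chi$ has norm $\ll r(\chi)^{|\Gamma|}$. Call $\chi$ bad if $r(\chi)>1$ and $L(s,\chi)$ has a zero with $\Re\rho\ge1-\eta_0$ and $|\Im\rho|\le r(\chi)$. If $\eta_0$ is small enough, there are $O(Q^{1/2})$ bad $\chi$ with $r(\chi)\le Q$. Let $\mathcal B$ be the set of the $r(\chi)$ with $\chi$ bad.

Now let $\chi$ occur for our $d$, and put $T=(\log X)^B$ with $B$ large. We claim that every zero with $|\Im\rho|\le T$ has $\Re\rho\le1-c_B/\xi$. This is clear for the finitely many $\chi$ with $r(\chi)=1$. Otherwise it holds for $|\Im\rho|\le r(\chi)$ because $\chi$ is not bad, and for $r(\chi)<|\Im\rho|\le T$ by the classical zero-free region. Since $x^{-c_B/\xi}\le\exp(-c_B\xi^2)$, the truncated explicit formula \cite[Chapter 5]{IK} gives the prime number theorem for $\chi$ with error $O(x(\log X)^{4-B})$. Summing over $\chi$ proves the lemma.
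\end{proof}

\subsection{A random descendant}
Fix a large $R>N$ and a small $\eta>0$. For each type $C$, let $E_C$ be the sum of $1/p$ over the primes $R<p\le X^\eta$ of type $C$. Then $E_C\sim|C|\xi/|\Gamma|$. Let $\kk$ be any multiset with multiplicities $k_C\in[E_C/2,2E_C]$. For each $C$ draw $k_C$ of these primes independently, giving $p$ the probability $1/(pE_C)$. Let $d$ be the product of all the primes drawn.

Call $d$ \emph{regular} if it is square-free and has no divisor in $\mathcal B$. In that case let $h$ be obtained from $f$ by applying $A_p^\pm$ for all $p\mid d$, with independent uniform signs. So $h$ is the part of $f_d$ on which the symbols $\leg mp$, $p\mid d$, take uniformly random prescribed values.

\begin{prop}\label{pr:random}
There is a $c_0>0$, depending only on $|\Gamma|$, with the following property. For large $X$, with probability at least $c_0$, either $d$ is not regular or $h$ is tight.
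\end{prop}
\begin{proof}
The expected number of drawn primes $p\le y$ is $O(\log\xi)$. Condition on these \emph{small} primes, assuming as we may that there are at most $\sqrt\xi$ of them. We reveal the primes one at a time. If the product of those revealed ceases to be regular, we stop and count the outcome as a success. Otherwise Lemma~\ref{le:cheb} applies to that product. By partial summation, if the next prime is not small and has type $[\sigma]$, then a uniformly chosen Frobenius at it in $\sigma H/H^2$ lies in a given set $Z$ with probability $\mu(Z)+O(1/\log X)$.

Choose a minimal $\kk'\subseteq\kk$ with $\gn(\kk')=\gn(\kk)$. It is reduced, and by Lemma~\ref{le:gain} it does not contain $[1]$. Divide the draws into a first group with types $\kk'$ and a second group with types $\kk-\kk'$. Put the small primes of each type into a group which has at least half of the draws of that type.

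\emph{The first group.} We apply Proposition~\ref{pr:exchange} to $\kk'$ repeatedly, starting with the small primes. For these $m\gg\xi$, whereas $|H/H^2|\le\exp(O(\sqrt\xi))$, so $Z$ is empty. Each later step fails with probability at most $2^{-m}+O(1/\log X)$, where $m\ge1$ is the number of remaining draws of that type in the group. Since $\prod_{m\ge1}(1-2^{-m})>\frac14$, the product $d'$ of the first group is optimal with probability at least $4^{-|\Gamma|}$. Then $f_{d'}$ is tight. Moreover $\ell_{f_{d'}}$ is unramified at every $p\mid d'$, so every descendant of index $d'$ is tight.

\emph{The second group.} We start with $s_1=0$. After the small primes, $s_1\le\sqrt\xi$ by Lemma~\ref{le:lip}(i). Consider a step $s\to s'$, with a prime which is not small, to which Proposition~\ref{pr:drift} applies. Up to errors $O(1/\log X)$, the value decreases with probability at least $\mu(U)$, and increases (by one) with probability at most $\mu(Z)/2\le\mu(U)/2$. Hence
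\[
\mathbb E\,(3/2)^{s'}\le\Bigl(1-\frac{\mu(U)}{12}+O\Bigl(\frac1{\log X}\Bigr)\Bigr)(3/2)^s .
\]
If $s=0$, then $s'\le1$, and $s'=0$ with probability at least $\frac12$. (If the process has stopped, put $s'=0$.) So in either case
\begin{equation}\label{eq:lyap}
\mathbb E\,(3/2)^{s'}\le a\,(3/2)^s+1,\qquad a=\begin{cases}1+1/\xi,&\sigma\ne1,\\49/50,&\sigma=1.\end{cases}
\end{equation}

Take the types $[\sigma]\ne[1]$ in turn. Apply \eqref{eq:lyap} to $s_\sigma$ until $|\Gamma|$ primes of this type remain, and use these to return to $s_1$ by Lemma~\ref{le:lip}(ii). If there are fewer than $|\Gamma|$ to begin with, use Lemma~\ref{le:lip}(i) instead. At the end $\mathbb E\,(3/2)^{s_1}\le\exp(O(\sqrt\xi))$.

There remain $\gg\xi$ split primes. After all but twelve of them, \eqref{eq:lyap} gives $\mathbb E\,(3/2)^{s_1}\le51$. So $s_1\le12$ with probability at least $\frac12$. Each of the last twelve steps gives $s'\le\max(s-1,0)$ with probability at least $\frac15$. Thus $c_0=4^{-|\Gamma|-1}5^{-12}$ is admissible.
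\end{proof}

\subsection{Counting}
The probability that $d$ is not regular is at most $4/R+\sum_{r\in\mathcal B,\,r>R}2^{\omega(r)}/r$. Also $\mathbb E\log d\le3\eta\log X$. So we can fix $R$ and $\eta<\frac1{10}$ such that, with probability at least $c_0/2$, $d$ is regular, $d\le X^{1/10}$ and $h$ is tight.

If $h$ is tight, then $w(h)\le W(\kk)$. So $d$ is optimal, $w(h)=w(f_d)$, and $\ell_h$ is the restriction of $\ell_{f_d}$ to the tuples with prescribed values of the $\iota_p$, $p\mid d$. In particular $h$ is rigid. The $2^{\omega(d)}$ choices of signs give disjoint supports. By Lemma~\ref{le:rigid}, $\Delta(f_d)$ is therefore at least $c_1$ times the proportion of the choices for which $h$ is tight. Let $\mathcal D$ be the set of regular optimal $d\le X^{1/10}$ arising from all our $\kk$. Then
\begin{equation}\label{eq:mass}
\sum_{d\in\mathcal D}\frac{\Delta(f_d)}d\ge\frac{c_0c_1}2\prod_C\ \sum_{E_C/2\le k\le2E_C}\frac{E_C^k}{k!}\gg\exp\Bigl(\sum_CE_C\Bigr)\gg\log X .
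\end{equation}

For $d\in\mathcal D$, consider the $m\in[X/d,MX/d]$ which are either prime, or of the form $p_1p_2$ with $X^{1/5}<p_1\le X^{1/4}$. As $\ell_{f_d}$ factors through $G_d/H_d^2$, we can apply Lemma~\ref{le:cheb} to each prime factor of $m$. It shows that $v(a_f(dm))=w(f_d)$ for at least
\[
\Bigl(c_M\Delta(f_d)-O\Bigl(\frac1{\log X}\Bigr)\Bigr)\frac X{d\log X}
\]
of these $m$, where $c_M>0$. The integers $dm$ are square-free and prime to $N$. They are distinct, since $d$ is the $X^\eta$-smooth part of $dm$. Summing over $d$ and using \eqref{eq:mass} proves Theorem~\ref{th:nv}.\qed

\section{Deduction of Theorem \ref{th:main} from Theorem \ref{th:nv}}\label{se:signs}
It suffices to prove the statement about patterns. Indeed, the pattern $(+1,-1)$ gives $\gg X$ intervals of bounded length which contain a sign change, and $\mathscr S_f\le\mathscr N_f\ll X$. Fix $0<\eta<1$ with $(1+\eta)^7\le M$. We use the normalised coefficients $c_f(n)$ of Lemma~\ref{le:nonsquare}.

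\subsection{Progressions on which the sign is constant}
Write $f=f_0+f_1$ with $f_0\in\mathcal U_\kappa(N)$ and $0\ne f_1\in S_\kappa^*(\Gamma_1(N))$. By Lemma~\ref{le:nonsquare} there is a $t\mid N^\infty$ such that Theorem~\ref{th:nv} applies to $U_tf_1$. Let $S_0$ be the set of $n=tm$, with $m>1$ square-free and prime to $N$, for which $a_{f_1}(n)\ne0$. It has $\gg x$ elements in $[x,(1+\eta)x]$ for all large $x$. The coefficients of $f_0$ vanish at all square multiples of elements of $S_0$, so $f$ and $f_1$ agree there.

Write $f_1=\sum_ig_i$, where the $g_i$ are eigenforms, with distinct systems of eigenvalues, for the $T(p^2)$ with $p\equiv1\pmod N$. Put $\|n\|=\sum_i|c_{g_i}(n)|$. Each $g_i$ is obtained from $f_1$ by a polynomial in these operators, and $B_p=p^{\lambda-1}$ for such $p$. By \eqref{eq:hecke} there is therefore a finite set $\mathcal R$ of positive integers such that, for $n\in S_0$ and $r\in\mathcal R$,
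\[
\|nr^2\|\ll\|n\|\ll\max_{r'\in\mathcal R}|c_f(nr'^2)| .
\]
Hence for each large $x$ there are $r\in\mathcal R$, a sign $\eps$, and a set $S\subseteq S_0\cap[x,(1+\eta)x]$ with $|S|\gg x$, such that
\begin{equation}\label{eq:dominant}
\eps\,c_f(mr^2)\ge\delta\|mr^2\|>0\qquad(m\in S).
\end{equation}
Apply Szemer\'edi's theorem \cite{Sz} to $S$ in blocks of a large fixed length $B$. This gives a $b_0\le B$ and at least $\delta'x$ integers $n$ with
\begin{equation}\label{eq:ap}
n+b_0,\ n+2b_0,\ \dots,\ n+Jb_0\in S .
\end{equation}
Here $\delta$, $\delta'$ and $B$ are positive and independent of $x$.

\subsection{Multipliers of equal size}
For $p\equiv1\pmod N$, Deligne's bound lets us write the eigenvalue of $T(p^2)$ on $g_i$ as $2p^{\lambda-1/2}\cos\vartheta_i(p)$, with $\vartheta_i(p)$ real. We have $\sin\vartheta_i(p)\ne0$ for all large $p$, since otherwise $\sqrt p$ lies in a fixed number field. For $p\nmid n$, \eqref{eq:hecke} gives
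\begin{equation}\label{eq:power}
c_{g_i}(np^{2e})=c_{g_i}(n)\,\frac{\sin((e+1)\vartheta_i(p))-\leg npp^{-1/2}\sin(e\vartheta_i(p))}{\sin\vartheta_i(p)} .
\end{equation}
The fraction tends to $\leg npp^{-1/2}$ as $(e+1)\vartheta_i(p)\to0$ modulo $2\pi$.

The following choices do not depend on $x$. Take an integer $I$ with $(1-2^{-J-1})^I<\delta'/8$, and then a large $P$. For each $r\in\mathcal R$ take a set $\mathcal P_r$ of $I$ primes $p\equiv1\pmod N$ in $[rP,(1+\eta)rP]$. By Dirichlet's approximation theorem there is a large $\Lambda$ for which all the numbers
\[
\frac\Lambda{\log p},\qquad\frac{\Lambda\vartheta_i(p)}{2\pi\log p}\qquad\Bigl(p\in\bigcup_r\mathcal P_r\Bigr)
\]
are as close to integers as we wish. For $p\in\mathcal P_r$, let $e+1$ be the integer nearest to $\Lambda/\log p$, and put $\rho=\rho(r,p)=rp^{e}$. If the approximation is good enough, then
\begin{equation}\label{eq:size}
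(1+\eta)^{-2}\le\rho P\exp(-\Lambda)\le1+\eta ,
\end{equation}
and the fractions in \eqref{eq:power} are within $\frac12\delta p^{-1/2}$ of $\leg npp^{-1/2}$. By \eqref{eq:dominant}, we then have
\begin{equation}\label{eq:sign}
\sgn a_f(m\rho^2)=\eps\leg mp\qquad(m\in S,\ p\nmid m).
\end{equation}

\subsection{Proof of Theorem \ref{th:main}}
Take $x=(1+\eta)^4XP^2\exp(-2\Lambda)$, and let $r,\eps,S,b_0$ be as above. Since $P$ is large, Weil's bound for character sums shows that, for each $p\in\mathcal P_r$, the conditions
\begin{equation}\label{eq:pattern}
\Bigl(\frac{n+jb_0}p\Bigr)=\eps\eps_j\qquad(1\le j\le J)
\end{equation}
hold for a proportion at least $2^{-J-1}$ of the classes $n$ modulo $p$. By the Chinese remainder theorem, at most $\delta'x/2$ integers $n\le2x$ fail \eqref{eq:pattern} for every $p\in\mathcal P_r$. So for some $p\in\mathcal P_r$, at least $\delta'x/(2I)\gg X$ integers $n$ satisfy both \eqref{eq:ap} and \eqref{eq:pattern}. For these $n$, the integers $(n+jb_0)\rho^2$ lie in $[X,MX]$ by \eqref{eq:size}, and $a_f$ has sign $\eps_j$ at them by \eqref{eq:sign}. This proves the theorem with $b=b_0\rho^2$.\qed

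\section{Siegel cusp forms}
We prove Theorem~\ref{th:siegel} using the reduction of B\"ocherer and Das \cite{BD}, in the form recalled in \cite[\S12]{DS}. From a primitive theta component of a Fourier--Jacobi coefficient of $F$, it produces a non-zero $f\in S_\kappa(\Gamma_1(N))$, with $\kappa=k-\frac{n-1}2\ge\frac52$ and $4\mid N$. This form is supported on integers prime to $N$, and each non-zero $a_f(m)$ equals $a_F(T)$ for some $T$ with $\det(2T)=m$. Since $\mathcal U_\kappa(N)=0$, Lemma~\ref{le:nonsquare} shows that Theorem~\ref{th:nv} applies to $f$. The result follows.\qed

\end{document}
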